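# The eighth moment of $\Gamma_1(q)$ $L$-functions, and the sixth moment at the central point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured asymptotic formula, with the constant $24024$, for the eighth moment of the $L$-functions of holomorphic newforms on $\Gamma_1(q)$, $q$ prime. It holds on average over any bounded interval of the critical line whose length $\eta$ satisfies $\eta\log q\to\infty$. At the central point we bound the eighth moment by $2+o(1)$ times the conjectured value, and we evaluate the sixth moment asymptotically. All results are unconditional.

## 1. Introduction

Fix an odd integer $k\ge3$. Let $q$ be a large prime and put $\mathscr L=\log q$. For an odd character $\chi$ mod $q$, let $\mathcal H_\chi$ be the basis of normalized newforms of $S_k(\Gamma_0(q),\chi)$. With the Petersson norm taken on $\Gamma_0(q)\backslash\mathbb H$, put
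$$\sum_{f}{}^{h}\alpha_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{f\in\mathcal H_\chi}\frac{\alpha_f}{\langle f,f\rangle},\qquad \mathbb E\,\alpha_f=\frac2{\phi(q)}\sum_{\chi(-1)=-1}\sum_f{}^{h}\alpha_f,$$
and let $\mathcal M_{2\ell}(t)=\mathbb E\,|L(\tfrac12+it,f)|^{2\ell}$. The moment conjectures [CFKRS] predict, for fixed $t$,
$$\mathcal M_6(t)\sim42\,\mathcal A_3\frac{\mathscr L^9}{9!},\qquad \mathcal M_8(t)\sim24024\,\mathcal A_4\frac{\mathscr L^{16}}{16!},$$
where
$$\mathcal A_3=\frac1{\zeta(3)},\qquad \mathcal A_4=\prod_p\Big(1-\frac1p\Big)^4\Big(1+\frac4p+\frac{10}{p^2}+\frac4{p^3}+\frac1{p^4}\Big).$$

### Previous results

Iwaniec and Li [IL] showed that this family does not satisfy an optimal large sieve inequality. Using their work, Djanković [Dj] proved $\mathcal M_6(0)\ll q^\epsilon$.

Chandee and Li [CL1] evaluated $\int\mathcal M_6(t)|\Gamma(\frac k2+it)|^6dt$ for $k\geq5$, with a power saving. Stucky [St] proved $\mathcal M_6(0)\ll\mathscr L^9$. An asymptotic formula for $\mathcal M_6(0)$ is conjectured in [CL1] and is Problem 16 of the list [HKMN].

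For the eighth moment, the best result I know is the bound $\mathcal M_8(0)\ll q^\epsilon$ of Chandee and Li [CL2]. They raise the problem of an asymptotic formula with a short average over $t$.

For Dirichlet $L$-functions averaged over the modulus, the analogous problems were solved in [CIS], [CLMR1] and [CLMR2].

### New results

Throughout, $C$ denotes a positive constant that may change from line to line. All constants may depend on $k$.

**Theorem 1.** *Let $T\ge2$ and let $I\subset[-T,T]$ be an interval of length $\eta>0$. Then*
$$\frac1\eta\int_I\mathcal M_8(t)\,dt=24024\,\mathcal A_4\frac{\mathscr L^{16}}{16!}\Big\{1+O\Big(\frac{T^C}{\sqrt{\eta\mathscr L}}+\frac{T^C\log\mathscr L}{\sqrt{\mathscr L}}\Big)\Big\}.$$

Partial integration gives the form of the result that corresponds to [CL1]:
$$\int_{\mathbb R}\mathcal M_8(t)\,|\Gamma(\tfrac k2+it)|^8dt\sim24024\,\mathcal A_4\frac{\mathscr L^{16}}{16!}\int_{\mathbb R}|\Gamma(\tfrac k2+it)|^8dt.$$
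To my knowledge this is the first asymptotic formula for an eighth moment in a family of $GL(2)$ $L$-functions.

**Theorem 2.** *For $T\geq 2$ and $|t|\le T$, and in particular for $t=0$,*
$$\mathcal M_8(t)\le24024\,\mathcal A_4\frac{\mathscr L^{16}}{16!}\Big\{2+O\Big(\frac{T^C\log\mathscr L}{\sqrt{\mathscr L}}\Big)\Big\}.$$

**Theorem 3.** *We have*
$$\mathcal M_6(0)=\frac{42}{\zeta(3)}\frac{\mathscr L^9}{9!}\Big\{1+O\Big(\frac{\log\mathscr L}{\sqrt{\mathscr L}}\Big)\Big\}.$$

We do not obtain an asymptotic formula for $\mathcal M_8(0)$ itself, nor any lower order terms.

### Method

The starting point is an idea of Blomer and Harcos [BH, §4.2], which builds on work of Young [Y]. They twist a Kloosterman sum modulo $c$ by $e(\pm(d_1^2m_1+d_2^2m_2)/(d_1d_2c))$. The result splits, over factorizations $c=gh$, into additive characters in $m_1$ and $m_2$ with denominators $d_2h$ and $d_1h$. The two variables can then be treated separately, and no shifted convolution sums are needed. In our family the average over $\chi$ forces $q$ to divide the factor that is removed. This is the conductor drop of [IL] and [CL1].

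We add three ingredients.

1. The Blomer–Harcos parametrization is injective in a strong sense (Lemma 8). This bounds the off-diagonal terms by major arc integrals with no loss of logarithms.
2. We first subtract from the coefficients a truncated Ramanujan expansion, which removes the major arcs. The subtracted part is almost annihilated by the family (Lemma 6), so no off-diagonal main term has to be computed. For related uses of major and minor arcs, see [HS] and [BF].
3. For Theorem 3 we dualize two of the six factors, so that exactly one root number remains.

Discarding the longest sums by a sharp mean value bound is a device that goes back to Soundararajan and Soundararajan–Young; see [CLMR1].

## 2. Tools

Let $\ell\in\{3,4\}$ and $\kappa=\ell^2-1$. Write $\|\alpha\|^2=\mathbb E|\alpha_f|^2$. We write $c_h$ for the Ramanujan sum and $\mathfrak g$ for the Gauss sum. A star restricts a sum to reduced residues or to primitive characters.

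A *bump* is a smooth function supported in $[1/2,2]$ whose $j$th derivative is $O_j(1)$. Each estimate below uses finitely many derivatives. So if the derivatives grow polynomially in a parameter, the estimate does too.

*Dyadic* numbers are $1,2,4,\dots$. Fix a bump $\omega$ with $\sum_{N\text{ dyadic}}\omega(y/N)=1$ for $y\ge1$. Fix also a smooth $V_0$ supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$.

### Standard facts

The Hecke eigenvalues satisfy $|\lambda_f(n)|\le\tau(n)$, $|\lambda_f(q)|=1$ and
$$\lambda_f(m)\lambda_f(n)=\sum_{d\mid(m,n)}\chi(d)\lambda_f(mn/d^2).\tag{2.1}$$
The function $\Lambda(s,f)=(\sqrt q/2\pi)^s\Gamma(s+\frac{k-1}2)L(s,f)$ equals $\varepsilon_f\Lambda(1-s,\bar f)$. By [AL, Theorem 2.1],
$$\varepsilon_f=\iota_k\,\mathfrak g(\chi)\overline{\lambda_f(q)}/\sqrt q,\tag{2.2}$$
where $|\iota_k|=1$ and $\iota_k$ depends only on $k$.

Petersson's formula [IK, Proposition 14.5] reads
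$$\sum_f{}^{h}\lambda_f(m)\overline{\lambda_f(n)}=1_{m=n}+2\pi i^{-k}\sum_{c\ge1}\frac1{qc}\sum_{x\,(qc)}^*\bar\chi(x)e\Big(\frac{mx+n\bar x}{qc}\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{qc}\Big).\tag{2.3}$$

For a bump $V$ and $(bq,h)=1$, the Voronoi formula [KMV, Theorem A.4] reads
$$\sum_m\frac{\lambda_f(m)}{\sqrt m}e\Big(\frac{bm}h\Big)V\Big(\frac mM\Big)=\varepsilon_f\chi(h)\sum_n\frac{\overline{\lambda_f(n)}}{\sqrt n}e\Big(-\frac{\overline{bq}\,n}h\Big)V^*\Big(\frac{nM}{qh^2}\Big).\tag{2.4}$$
Here $V^*(y)=2\pi\sqrt y\int V(x)J_{k-1}(4\pi\sqrt{xy})x^{-1/2}dx$, and $V^*(y)\ll y^\sigma$ for each fixed $\sigma\le3/2$.

Finally, let $0\le g\le\tau^C$ be multiplicative with $g(p)=c+O(p^{-1/2})$. Then by [Sh],
$$\sum_{n\le x}g(n)\ll x(\log2x)^{c-1}.\tag{2.5}$$

### Four lemmas

**Lemma 1.** *(a) If $S$ is $1$-periodic and $M,Q>0$, then*
$$\sum_{r\ge1}\sum^*_{b\,(r)}\int_{\mathbb R}\Big|S\Big(\frac br+\beta\Big)\Big|^2\Big(1+\frac{r(1+M|\beta|)}Q\Big)^{-4}d\beta\ll\Big(1+\frac{Q^2}M\Big)\int_0^1|S|^2.$$
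*(b) For any coefficients $y(b,n)$,*
$$\Big\|\sum_{b,n}y(b,n)\chi(b)\lambda_f(n)\Big\|^2\ll\sum_{b,n}\Big(1+\frac bq\Big)^2\Big(1+\frac nq\Big)^2|y(b,n)|^2.$$
*The same holds with $\overline{\lambda_f(n)}$ in place of $\lambda_f(n)$.*

*Proof.* A convex set of area $A$, symmetric about the origin, contains $O(1+A)$ primitive lattice points. Indeed, if they are collinear there are at most two, and otherwise Pick's theorem applies.

So for each $\alpha$ there are $O(1+K^2/M)$ reduced fractions $b/r$ with $r+M|r\alpha-b|\le K$. Summing over $K=2^jQ$ gives (a).

Likewise, for each $z\in\mathbb H$, there are $O(1+X/q)$ elements $\gamma\in\Gamma_\infty\backslash\Gamma_0(q)$ with $\Im\gamma z\ge1/X$. Hence any $F=\sum a_ne(nz)$ in $S_k(\Gamma_0(q),\chi)$ satisfies
$$\sum_{n\le X}|a_n|^2n^{1-k}\ll\int_{1/X}^\infty\int_0^1|F|^2y^{k-2}dx\,dy\ll(1+X/q)\langle F,F\rangle.$$
By duality, $\sum_f^h|\sum_{n\le X}y_n\lambda_f(n)|^2\ll(1+X/q)\sum|y_n|^2$. Part (b) follows by dyadic subdivision, Cauchy's inequality and orthogonality of characters. ∎

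**Lemma 2.** *Let $S_i(\beta)=\sum_mu_i(m)e(m\beta)$, where $u_i$ is supported in $[M_i/2,2M_i]$. For $Z>0$,*
$$\frac Z{\sqrt{M_1M_2}}\sum_{m_1,m_2}u_1(m_1)u_2(m_2)J_{k-1}\Big(4\pi Z\sqrt{\frac{m_1m_2}{M_1M_2}}\Big)\ll\min(1,Z^3)\prod_{i=1}^2\Big(\int_{\mathbb R}|S_i(\beta)|^2\Big(1+\frac{M_i|\beta|}{1+Z}\Big)^{-4}d\beta\Big)^{1/2}.$$

*Proof.* Put $J(x,y)=V_0(x)V_0(y)J_{k-1}(4\pi Z\sqrt{xy})$ and $\mathcal D=1-(2\pi(1+Z))^{-2}\partial^2$. We claim that the operator on $L^2(\mathbb R)$ with kernel $\mathcal D_x\mathcal D_yJ$ has norm $\ll Z^{-1}\min(1,Z^3)$.

For $Z\le1$ the kernel is $O(Z^2)$, which suffices. For $Z\ge1$, use $2J_\nu'=J_{\nu-1}-J_{\nu+1}$. The kernel is then a sum of $O(1)$ terms $V_1(x)V_2(y)J_\nu(4\pi Z\sqrt{xy})$, with $\nu\in\mathbb Z$ and $V_1,V_2$ bounded. The Hankel transform with kernel $2\pi ZJ_\nu(4\pi Z\sqrt{xy})$ is unitary on $L^2(0,\infty)$, so the claim follows.

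By Plancherel, the same norm bound holds for the kernel $\widehat J(\xi_1,\xi_2)\prod_i(1+\xi_i^2/(1+Z)^2)$. The sum over $m_1,m_2$ equals $\iint\widehat J(\xi_1,\xi_2)S_1(\xi_1/M_1)S_2(\xi_2/M_2)\,d\xi_1d\xi_2$, and the lemma follows. ∎

**Lemma 3.** *Let $V$ be a bump or $V_0$, and put $K(\xi,t)=\int V(x)e(\xi x)x^{it}dx$. Suppose $\varpi>0$ satisfies $\varpi(y)/\varpi(y')\le\max(y/y',y'/y)^{10}$. Then the integral operator with kernel $K$, and its transpose, have norm $O(1)$ on $L^2(\mathbb R,\varpi(1+|t|)dt)$.*

*Proof.* Without the weight, this is Plancherel for the Mellin and Fourier transforms.

Now restrict to $1+|\xi|\in[2^i,2^{i+1})$ and $1+|t|\in[2^j,2^{j+1})$. If $|i-j|>10$, integration by parts gives $K\ll_A2^{-A\max(i,j)}$. So every such block has weighted norm $O(2^{-|i-j|})$, and Schur's test finishes the proof. ∎

For a bump $V$ and a primitive character $\psi$, put $\widetilde V_\xi(s)=\int V(x)e(\xi x)x^{s-1}dx$ and
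$$\Delta_\psi(X,\xi)=\sum_n\tau_\ell(n)\psi(n)V\Big(\frac nX\Big)e\Big(\frac{n\xi}X\Big)-\operatorname*{Res}_{s=1}L(s,\psi)^\ell X^s\widetilde V_\xi(s).$$

**Lemma 4.** *For $X>0$ and $Q\ge1$,*
$$\sum_r\frac r{\phi(r)}\sum^*_{\psi\,(r)}\int_{r(1+|\xi|)\le Q}|\Delta_\psi(X,\xi)|^2d\xi\ll(XQ^2+Q^4)\log^\kappa(2+Q^4/X).$$

*Proof.* We first show that, for $y_n$ supported in $[Y,2Y]$,
$$\sum_r\frac r{\phi(r)}\sum^*_{\psi\,(r)}\int_{\mathbb R}\Big|\sum_ny_n\psi(n)n^{it}\Big|^2\Big(1+\frac{r(1+|t|)}Q\Big)^{-4}dt\ll(Q^2+Y)\sum_n|y_n|^2.\tag{2.6}$$
With $K$ formed from $V_0$, we have $(n/Y)^{it}=\int K(\xi,t)e(-n\xi/Y)d\xi$. So Lemma 3 lets us replace $n^{it}$ by $e(-nt/Y)$. Then (2.6) follows from Lemma 1(a) and the Gauss sum inequality
$$\frac r{\phi(r)}\sum^*_\psi\Big|\sum_n z_n\psi(n)\Big|^2\le\sum_b^*\Big|\sum_n z_ne(bn/r)\Big|^2.$$

By dyadic subdivision, it suffices to prove the lemma for the range $Q/2<r(1+|\xi|)\le Q$. We use Ramachandra's reflection method. By the functional equation,
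$$\Delta_\psi(X,\xi)=\frac1{2\pi i}\int_{(-1/4)}\Gamma_\psi(s)\sum_n\frac{\tau_\ell(n)\bar\psi(n)}{n^{1-s}}X^s\widetilde V_\xi(s)\,ds.$$
Here $\Gamma_\psi$ is holomorphic for $\Re s<1$, and $\Gamma_\psi(\sigma+it)\ll(r(1+|t|))^{\ell(1/2-\sigma)}$ for $-1/4\le\sigma\le3/4$.

Put $Y_0=Q^\ell/X$ and split the sum into dyadic blocks $[Y,2Y)$. If $Y\le Y_0$, move the line to $\sigma=3/4$. Otherwise keep $\sigma=-1/4$.

Apply Lemma 3 with $\varpi(y)=\min(ry/Q,Q/(ry))^{10}$, and then (2.6). The mean square of one block is
$$\ll X(Y/Y_0)^{2\sigma-1}(Q^2+Y)(\log2Y)^\kappa.$$
By Minkowski's inequality the total is $\ll X(Q^2+Y_0)\log^\kappa(2+Y_0)$. ∎

## 3. The coefficients of $L(s,f)^\ell$

Cauchy's identity for Schur polynomials gives
$$L(s,f)^\ell=\sum_{a,m\ge1}\frac{B(a,m)\chi(a)\lambda_f(m)}{(a^2m)^s}.$$
Here $B=B_\ell$ is multiplicative in the pair $(a,m)$, and $B_\ell(p^i,p^j)=s_{(i+j,i)}(1^\ell)$. Explicitly,
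$$B_3(p^i,p^j)=\tfrac12(i+1)(j+1)(i+j+2),$$
$$B_4(p^i,p^j)=\tfrac1{12}(i+1)(i+2)(j+1)(i+j+2)(i+j+3).$$
Thus $B(1,m)=\tau_\ell(m)$ and $B(a,m)\le\tau(a)^4\tau_\ell(m)$. Since these are polynomials of degree $\ell-1$ in $j$,
$$\sum_m\frac{B(a,dm)}{m^s}=\zeta(s)^\ell\sum_{n\mid(ad)^3}\frac{\rho_{a,d}(n)}{n^s},\qquad\sum_n|\rho_{a,d}(n)|\le\tau(ad)^C.\tag{3.1}$$

We write $X\preccurlyeq Y$, or $X=O^*(Y)$, to mean $X\ll_\epsilon a^\epsilon Y$ for all $\epsilon>0$. Let $a_p$ be the $p$-part of $a$, and put
$$C_a=\prod_p\Big(1-\frac1p\Big)^{\ell^2}\sum_{j\ge0}\frac{B(a_p,p^j)^2}{p^j}.$$
Then $C_a\preccurlyeq1$. The series $\sum_{i,j}B_\ell(p^i,p^j)^2x^{2i+j}$ is the Hilbert series of the variety of $\ell\times\ell$ matrices of rank at most $2$. It equals
$$\frac{1-x^3}{(1-x)^9}\quad(\ell=3),\qquad\frac{1+4x+10x^2+4x^3+x^4}{(1-x)^{12}}\quad(\ell=4).$$
Hence
$$\sum_aC_a\,a^{-2}=\mathcal A_\ell.\tag{3.2}$$
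(For $\ell=3$ this is the series defining the arithmetic factor in [CL1, §2]. The simplified Euler factor printed in the introduction of the arXiv version of [CL1] differs from it.)

Next define $G_{a,h}$ and $P_{a,h}$ by
$$\sum_m\frac{B(a,m)c_h(m)}{m^{1+z}}=\phi(h)\zeta(1+z)^\ell G_{a,h}(z),\qquad P_{a,h}(x)=\operatorname*{Res}_{z=0}\zeta(1+z)^\ell G_{a,h}(z)x^z.\tag{3.3}$$
Then $P_{a,h}(x)$ is a real polynomial in $\log x$. By (3.1),
$$\phi(h)G_{a,h}(z)=\sum_{d\mid h}\mu(h/d)d^{-z}\sum_n\rho_{a,d}(n)n^{-1-z}.\tag{3.4}$$
The function $G_{a,h}$ is multiplicative in the pair $(a,h)$. For $|z|\le1/20$,
$$pG_{1,p}(z)=\ell p^{-z}-1+O(p^{-1/2}),\qquad|G_{p^i,p^j}(z)|\le((i+1)(j+1))^Cp^{-j+j|z|}.\tag{3.5}$$
Since $|\ell p^{-z}-1|\le\ell p^{|z|}-1\le(\ell-1)p^{2|z|}$, it follows that
$$G_{a,h}(z)\preccurlyeq h^{2|z|}\nu(h)/h,$$
where $\nu\le\tau^C$ is multiplicative and $\nu(p)=\ell-1+O(p^{-1/2})$.

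Put $p_h=\mathscr L^{\ell-1}\nu(h)/h$. Apply Cauchy's formula on $|z|=1/\mathscr L$, and use (2.5). For $h,H\le q^2$ and $|\log x|\ll\mathscr L$ we get
$$x^jP^{(j)}_{a,h}(x)\preccurlyeq_jp_h,\qquad\sum_{H<h\le2H}hp_h^2\ll\mathscr L^{\kappa-1}.\tag{3.6}$$

Define numbers $e_{ij}$ by
$$\sum_{i,j}e_{ij}X^iY^j=\frac{(1-X)^\ell(1-Y)^\ell}{(1-X-Y)^2}=\sum_{n\ge0}(n+1)(XY)^n\big((1-X)(1-Y)\big)^{\ell-2-n},$$
and a homogeneous polynomial of degree $\kappa$ by
$$\Phi(u,v)=\sum_{0\le i,j<\ell}e_{ij}\frac{(u-v)^{2\ell-2-i-j}\,v^{(\ell-1)^2+i+j}}{(\ell-1-i)!\,(\ell-1-j)!\,((\ell-1)^2+i+j)!}.$$

**Lemma 5.** *For $0<H\le q$ and $|\log x|\ll\mathscr L$,*
$$\mathfrak S_{a,H}(x):=\sum_{h\le H}\phi(h)P_{a,h}(x)^2=C_a\Phi(\log x,\log^+H)+O^*(\mathscr L^{\kappa-1}).$$

*Proof.* We may assume $H\ge1$. By (3.6) we may replace the sharp cutoff by $\Psi(h/H)$, where $\Psi$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$.

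By (3.5),
$$\sum_h\frac{\phi(h)G_{a,h}(z)G_{a,h}(w)}{h^s}=\frac{\zeta(1+s+z+w)^{\ell^2}\zeta(1+s)}{\zeta(1+s+z)^\ell\zeta(1+s+w)^\ell}E_a(s,z,w),$$
where $E_a$ is holomorphic and $\preccurlyeq1$ for $\Re s\ge-1/20$ and $|z|,|w|\le1/20$.

We claim that $E_a(0,0,0)=C_a$. Consider the function $y\mapsto B(a_p,p^{v_p(y)})$ on $\mathbb Z_p$. Its Fourier coefficient at each of the $\phi(p^j)$ additive characters of order $p^j$ is $(1-1/p)^{1-\ell}G_{a_p,p^j}(0)$. Parseval's identity gives
$$\sum_j\phi(p^j)G_{a_p,p^j}(0)^2=(1-1/p)^{2\ell-1}\sum_jB(a_p,p^j)^2p^{-j}.$$
Multiplying by $(1-1/p)^{(\ell-1)^2}$ proves the claim.

Now write the two residues as integrals over $|z|=|w|=1/\mathscr L$, and apply Mellin inversion to $\Psi$ on $\Re s=3/\mathscr L$. The $z$- and $w$-integrations cost a factor $O(\mathscr L^{2\ell-2})$.

The range $|\Im s|\ge1$ contributes $O^*(\mathscr L^{2\ell-2})$, by the classical bound $\zeta(\sigma+it)^{\pm1}\ll\log^7(2+|t|)$ for $\sigma\ge1$, $|t|\geq1/2$.

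For $|\Im s|\le1$, replace the zeta factors, $E_a$ and the Mellin transform of $\Psi$ by their leading terms at the origin. The error is
$$\preccurlyeq\mathscr L^{2\ell-2}\int|s|^{-(\ell-1)^2}|ds|\ll\mathscr L^{\kappa-1}.$$
After extending the integral back to the whole line, we are left with
$$\frac{C_a}{(2\pi i)^3}\oint\oint\int\frac{x^{z+w}H^s(s+z)^\ell(s+w)^\ell}{z^\ell w^\ell s^2(s+z+w)^{\ell^2}}\,ds\,dz\,dw.$$
Put $s'=s+z+w$ and expand in powers of $z/s'$ and $w/s'$. This gives $C_a\Phi(\log x,\log H)$. ∎

Set $\gamma_\ell(u)=u^\kappa/\kappa!-\Phi(u,v)$ with $v=\max(u-1,0)$; compare [RS]. Explicitly,
$$\gamma_3(u)=\frac{u^8}{8!}-\Big(\frac{v^4}{4\cdot4!}-\frac{v^5}{5!}+\frac{3v^6}{6!}+\frac{3v^8}{8!}\Big),$$
$$\gamma_4(u)=\frac{u^{15}}{15!}-\Big(\frac{v^9}{36\cdot9!}-\frac{v^{10}}{3\cdot10!}+\frac{11v^{11}}{6\cdot11!}-\frac{4v^{12}}{12!}+\frac{6v^{13}}{13!}+\frac{4v^{15}}{15!}\Big).$$
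Therefore
$$9!\int_0^{3/2}\gamma_3=\frac{19683-8931}{512}=21,\qquad16!\int_0^2\gamma_4=65536-53524=12012.\tag{3.7}$$

## 4. The main mean value theorem

Put
$$D_f(W)=\sum_{a,m}\frac{B(a,m)\chi(a)\lambda_f(m)}{a\sqrt m}W(a^2m).$$
Call a smooth function $W$ *admissible* if $y^jW^{(j)}(y)\ll_j(1+y/q^2)^{-10}$ for all $j\ge0$.

**Proposition.** *(a) For a bump $V$ and dyadic $N$, we have $\|D(V(\cdot/N))\|\ll\mathscr L^{\kappa/2}(1+N/q^2)^2$.*

*(b) For admissible $W$,*
$$\|D(W)\|^2=\mathcal A_\ell\mathscr L^\kappa\int_1^{q^2}|W(y)|^2\gamma_\ell\Big(\frac{\log y}{\mathscr L}\Big)\frac{dy}y+O(\mathscr L^{\kappa+1/2}\log\mathscr L).$$

For each dyadic $N\le q^3$ let $V_N$ be a bump, and put $W_N(y)=V_N(y/N)$. Let $R_N=\frac12\min(N/q,q)$, so that $R_N^2\le N$. Define
$$B_N^\sharp(a,m)=\sum_{h\le R_N/a}c_h(m)P_{a,h}(m),\qquad B_N^\flat=B-B_N^\sharp.$$
Correspondingly $D(W_N)=D_N^\sharp+D_N^\flat$. Only $a$ with $a^2\le2N$ occur.

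### 4.1 The subtracted part

**Lemma 6.** *For any set of dyadic $N\le q^3$, we have $\|\sum_ND_N^\sharp\|^2\ll\mathscr L^\kappa$.*

*Proof.* Open $c_h(m)$ and apply (2.4), noting that $h<q$. By (3.6),
$$D_N^\sharp=\varepsilon_f\sum_{ah\le R_N}\chi(ah)\sum_n\overline{\lambda_f(n)}\frac{c_h(n)}{a\sqrt n}\Xi_N(a,h,n),$$
where $\Xi_N$ is independent of $f$ and
$$\Xi_N(a,h,n)\preccurlyeq p_h\min(y,y^{-2}),\qquad y=\frac{nN}{q(ah)^2}.$$
The condition $ah\le R_N$ gives $y\ge n/(ah)$. Summing over the dyadic $N$ that satisfy it, we get $\sum_N|\Xi_N|\preccurlyeq p_h(1+n/(ah))^{-2}$.

Apply Lemma 1(b) with $b=ah<q$. Then apply Cauchy's inequality to the sum over $a\mid b$, with weights $a^{-1/2}$. The mean square is
$$\ll\sum_{ah<q}\frac{\sigma_{-1/2}(ah)\,p_h^2}{a^{3/2-\epsilon}}\sum_n\frac{(h,n)^2}n\Big(1+\frac n{ah}\Big)^{-2}.$$
The inner sum is $\ll\sum_{d\mid h}d\log(2ah/d)\preccurlyeq h\,\sigma_{-1/2}(h)$. By (2.5) the total is
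$$\ll\mathscr L^{2\ell-2}\sum_{h<q}\frac{\nu(h)^2\sigma_{-1/2}(h)^2}{h}\ll\mathscr L^\kappa.\qquad∎$$

### 4.2 The remainder is small on the major arcs

With $M=N/a^2$, put
$$S_{N,a}(\alpha)=\sum_m\frac{B_N^\flat(a,m)}{\sqrt m}V_N\Big(\frac mM\Big)e(m\alpha),$$
$$\mathcal E_N(U,Q)=\sum_{ar\le U}\frac1{a^2}\sum^*_{b\,(r)}\int_{\mathbb R}\Big|S_{N,a}\Big(\frac br+\beta\Big)\Big|^2\Big(1+\frac{ar(1+M|\beta|)}Q\Big)^{-4}d\beta.$$

**Lemma 7.** *We have $\int_0^1|S_{N,a}|^2\preccurlyeq\mathscr L^\kappa$. Moreover, for $U,Q>0$,*
$$\mathcal E_N(U,Q)\ll\mathscr L^\kappa(1+Q^2/N),\tag{4.1}$$
$$\mathcal E_N(U,Q)\ll\mathscr L^\kappa Q^2/N+\mathscr L^{\kappa-1}1_{U>R_N}\log(2U/R_N).\tag{4.2}$$

*Proof.* Fix $a$, and put $H=R_N/a\le\sqrt M$ and $V(x)=V_N(x)/\sqrt x$. Let $S$ be defined like $S_{N,a}$, with $B$ in place of $B_N^\flat$. Put
$$I_h(\beta)=M^{-1/2}\int P_{a,h}(x)V(x/M)e(\beta x)\,dx\preccurlyeq p_h\sqrt M(1+M|\beta|)^{-3}.$$
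By Poisson summation,
$$S_{N,a}(\alpha)=S(\alpha)-\sum_{b'/h}I_h(\alpha-b'/h),$$
where the sum is over all reduced fractions in $\mathbb Q$ with $h\le H$.

These fractions are $1/M$-spaced. So for any subset $\mathcal F$ of them, Cauchy's inequality gives
$$\Big|\sum_{\mathcal F}I_h(\alpha-b'/h)\Big|^2\preccurlyeq\sum_{\mathcal F}p_h^2M(1+M|\alpha-b'/h|)^{-4}.\tag{4.3}$$
Together with (2.5) and (3.6), this proves the first assertion. Then (4.1) follows from Lemma 1(a).

For (4.2), it suffices to prove that for every $K>0$,
$$\sum_{r\le U/a}\sum^*_{b\,(r)}\int_{r(1+M|\beta|)\le K}\Big|S_{N,a}\Big(\frac br+\beta\Big)\Big|^2d\beta\preccurlyeq\mathscr L^\kappa\frac{K^2}M+\mathscr L^{\kappa-1}1_{U>R_N}\log\frac{2U}{R_N}.\tag{4.4}$$
Indeed, we then sum over $K=2^jQ/a$ with weights $16^{-j}$, and over $a$.

By Lemma 1(a) we may assume $K\le\sqrt M/2$. For $\alpha=b/r+\beta$, write
$$S_{N,a}(\alpha)=\big(S(\alpha)-I_r(\beta)\big)+1_{r>H}I_r(\beta)-\sum_{b'/h\ne b/r}I_h(\alpha-b'/h).$$

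*The second term* contributes $\preccurlyeq\sum_{H<r\le\min(K,U/a)}rp_r^2$ to (4.4). This is acceptable by (3.6).

*In the third term,*
$$|\alpha-b'/h|\ge\frac1{r\sqrt M}-\frac K{rM}\ge\frac1{2K\sqrt M}.$$
So in (4.3) we may replace the exponent $-4$ by $-2$ and gain a factor $O(K^2/M)$. The arcs have bounded overlap, by the proof of Lemma 1(a). Hence this term contributes $\preccurlyeq\mathscr L^\kappa K^2/M$.

*For the first term,* apply Parseval on $(\mathbb Z/r\mathbb Z)^\times$. Each character mod $r$ is induced by a primitive character $\psi$ mod $r_0$, where $r=r_0v$. By [Mi, Lemma 3.1.3],
$$\sum^*_{b\,(r)}\bar\psi(b)e\Big(\frac{bm}r\Big)=\mathfrak g(\bar\psi)\sum_{d\mid(m,v)}d\,\mu\Big(\frac vd\Big)\bar\psi\Big(\frac vd\Big)\psi\Big(\frac md\Big).$$
With (3.1) this gives
$$\sum^*_{b\,(r)}\bar\psi(b)\Big(S\Big(\frac br+\beta\Big)-I_r(\beta)\Big)=\frac{\mathfrak g(\bar\psi)}{\sqrt M}\sum_{d\mid v}d\,\mu\Big(\frac vd\Big)\bar\psi\Big(\frac vd\Big)\sum_n\rho_{a,d}(n)\psi(n)\Delta_\psi\Big(\frac M{dn},M\beta\Big).$$
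When $r_0=1$, the polar terms add up to $\phi(r)I_r(\beta)$ by (3.3).

Now use Cauchy's inequality, the bound $\phi(r)\ge\phi(r_0)\phi(v)$, and Lemma 4 with $Q=K/v$. The contribution to (4.4) is
$$\preccurlyeq\frac{\mathscr L^\kappa}{M^2}\sum_{v\le K}\frac{\tau(v)^C}{\phi(v)}\max_{d\mid v}d^2\Big(\frac{MK^2}{dv^2}+\frac{K^4}{v^4}\Big)\ll\mathscr L^\kappa\frac{K^2}M.\qquad∎$$

### 4.3 The off-diagonal terms

Put
$$\operatorname{Diag}(N_1,N_2)=\sum_{q\nmid a}\sum_m\frac{B_{N_1}^\flat(a,m)B_{N_2}^\flat(a,m)}{a^2m}W_{N_1}(a^2m)\overline{W_{N_2}(a^2m)},$$
$$\operatorname{Off}(N_1,N_2)=\mathbb E\,D_{N_1}^\flat\overline{D_{N_2}^\flat}-\operatorname{Diag}(N_1,N_2).$$

**Lemma 8.** *For $N\le q^3$, we have $\operatorname{Off}(N,N)\ll\mathscr L^\kappa(1+N/q^2)^2$. For $N_1\le N_2\le q^2$,*
$$\operatorname{Off}(N_1,N_2)\ll\mathscr L^{\kappa+2}\frac{\sqrt{N_2}}q+\mathscr L^{\kappa-1/2}\sqrt{\frac{N_1}{N_2}}+q^{-1/2}.$$

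*Proof.* Let $N_1\le N_2\le q^3$. Apply (2.3) and sum over $\chi$.

The first term of (2.3) gives $\operatorname{Diag}$, together with terms in which $a_1\ne a_2$ and $a_1\equiv\pm a_2\pmod q$. In these terms $\max(a_1,a_2)>q/2$. Since $B_N^\flat\ll q^\epsilon$, they contribute $O(q^{-1/2})$.

Let $M_i=N_i/a_i^2$, and let $u_i$ be the coefficients of $S_{N_i,a_i}$. The remaining terms are bounded by the sum of
$$\frac{2\pi}{a_1a_2qc}\Big|\sum_{m_1,m_2}u_1(m_1)\overline{u_2(m_2)}\,e\Big(\pm\frac{m_1x+m_2\bar x}{qc}\Big)J_{k-1}\Big(\frac{4\pi\sqrt{m_1m_2}}{qc}\Big)\Big|.\tag{4.5}$$
The sum runs over both signs, over $a_1,a_2$ prime to $q$, over $c\ge1$, and over $x\in(\mathbb Z/qc\mathbb Z)^\times$ with $a_2x\equiv a_1\pmod q$.

*Parametrization.* Following [BH], write $a_i=\delta d_i$ with $(d_1,d_2)=1$, and define integers
$$y_1=(d_2x-d_1)/q,\qquad y_2=(d_1\bar x-d_2)/q.$$
Then $y_2\equiv-\bar xy_1\pmod c$, so $(y_1,c)=(y_2,c)$. Call this number $g$. Also $(y_1,d_2)=(y_2,d_1)=1$.

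Put $b_i=y_i/g$, $r_1=d_2c/g$ and $r_2=d_1c/g$. Then $(b_i,r_i)=1$ and
$$\frac x{qc}=\frac{b_1}{r_1}+\beta_1,\qquad\frac{\bar x}{qc}=\frac{b_2}{r_2}+\beta_2,\qquad\beta_i=\frac{a_i^2}{a_1a_2qc}.$$
With $n=\delta g$, we have $a_1a_2c=na_1r_1=na_2r_2$.

*Injectivity.* For fixed $\delta$ and $g$, the pair $(a_1,\ b_1/r_1\bmod1)$ determines $(a_1,a_2,c,x)$. Indeed,
$$(qgb_1+d_1,r_1)=(d_2x,\,d_2c/g)=d_2.$$
This recovers $a_2$, then $c$, and then $x$ mod $qc$. By symmetry, the same is true of $(a_2,\ b_2/r_2\bmod1)$.

*Separation of variables.* Apply Lemma 2 to (4.5) with
$$Z=\frac{\sqrt{M_1M_2}}{qc}=\frac{\sqrt{N_1N_2}}{qna_ir_i}.$$
Let $j\ge0$ be the least integer with $Z\ge2^{-j}$. Put
$$U=Q_1=\frac{2^j\sqrt{N_1N_2}}{qn},\qquad Q_2=\frac{2^jN_2}{qn}.$$
Then $a_ir_i\le U$, $a_ir_i(1+Z)\le2U$, and $a_ir_iM_i\beta_i=N_i/(qn)\le Q_i$. Hence
$$1+\frac{a_ir_i(1+M_i|\beta|)}{Q_i}\ll1+\frac{M_i|\beta-\beta_i|}{1+Z}.$$
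So (4.5) is $O(8^{-j})$ times the geometric mean of one term of $\mathcal E_{N_1}(U,Q_1)$ and one term of $\mathcal E_{N_2}(U,Q_2)$. Up to a fixed choice of signs, these terms are indexed by $(a_i,b_i/r_i)$.

By injectivity, no term is repeated when $j,\delta,g$ and the sign are fixed. By Cauchy's inequality, the sum of all the terms (4.5) is
$$\ll\sum_{j\ge0}8^{-j}\sum_{n\ge1}\tau(n)\,\mathcal E_{N_1}(U,Q_1)^{1/2}\mathcal E_{N_2}(U,Q_2)^{1/2}.\tag{4.6}$$

*Conclusion.* Suppose first that $N_1=N_2=N$. Since $R_N^2\le N$, (4.2) gives
$$\mathcal E_N(U,U)\ll\mathscr L^\kappa U^2/R_N^2\ll\mathscr L^\kappa4^jn^{-2}(1+N/q^2)^2.$$
This proves the first claim.

Suppose next that $N_2\le q^2$. Only $n\le2^jq$ contribute, since otherwise $U<1$. We have $Q_i^2/N_i=4^jN_2/(qn)^2$. So (4.1) gives $\mathcal E_{N_1}(U,Q_1)\ll4^j\mathscr L^\kappa$, and (4.2) gives
$$\mathcal E_{N_2}(U,Q_2)\ll\mathscr L^\kappa\frac{4^jN_2}{q^2n^2}+\mathscr L^{\kappa-1}(j+1)\,1_{n<2^{j+1}\sqrt{N_1/N_2}}.$$
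Inserting these bounds in (4.6) proves the second claim. ∎

### 4.4 The diagonal terms

**Lemma 9.** *Let $N_1,N_2\le q^2\mathscr L^{-6}$. Then $\operatorname{Diag}(N_1,N_2)=0$ unless $N_1/N_2\in\{\frac12,1,2\}$. In that case,*
$$\operatorname{Diag}(N_1,N_2)=\mathcal A_\ell\mathscr L^\kappa\int W_{N_1}(y)\overline{W_{N_2}(y)}\,\gamma_\ell\Big(\frac{\log y}{\mathscr L}\Big)\frac{dy}y+O(\mathscr L^{\kappa-1}).$$

*Proof.* The vanishing is clear from the supports. Fix $a$ with $a^2\le2N_1$. Put $M=N_1/a^2$, $H_i=R_{N_i}/a$ and $F(x)=W_{N_1}(a^2x)\overline{W_{N_2}(a^2x)}/x$. We evaluate three sums.

First, $\zeta(s)^{-\ell^2}\sum_mB(a,m)^2m^{-s}$ is holomorphic and $\preccurlyeq1$ for $\Re s\ge3/4$, and it equals $C_a$ at $s=1$. By Mellin inversion,
$$\sum_mB(a,m)^2F(m)=C_a\int F(x)\frac{(\log x)^\kappa}{\kappa!}dx+O^*(\mathscr L^{\kappa-1}).$$

Second, use (3.3) and (3.4), and move the contour to $\Re z=-3/4$. This gives
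$$\sum_mB(a,m)c_h(m)P_{a,h}(m)F(m)=\phi(h)\int P_{a,h}^2F+O^*(p_hh^{4/5}M^{-3/4}).$$
Summing over $h\le H_i\ll\sqrt M$ gives
$$\sum_mB(a,m)B_{N_i}^\sharp(a,m)F(m)=\int F\,\mathfrak S_{a,H_i}+O^*(\mathscr L^{\ell-1}).$$

Third, open both Ramanujan sums in $\sum_mB_{N_1}^\sharp B_{N_2}^\sharp F$ and apply Poisson summation. Equal fractions give $\int F\,\mathfrak S_{a,\min(H_1,H_2)}$. A pair of distinct fractions $b/h\in[0,1)$ and $b'/h'\in\mathbb Q$ gives
$$O^*\big((p_h^2+p_{h'}^2)(M|b/h-b'/h'|)^{-2}\big).$$
The fractions are spaced by $\gg H_1^{-2}$, and $H_1^2/M\le\mathscr L^{-6}$. So these pairs contribute $\preccurlyeq\mathscr L^\kappa(H_1^2/M)^2\ll\mathscr L^{\kappa-1}$.

Now apply Lemma 5, and put $y=a^2x$. On the support of $F$ we have $\log x=\log y+O^*(1)$ and $\log^+H_i=\log^+(y/q)+O^*(1)$. Therefore
$$\sum_mB_{N_1}^\flat B_{N_2}^\flat F=C_a\mathscr L^\kappa\int W_{N_1}\overline{W_{N_2}}\,\gamma_\ell\Big(\frac{\log y}{\mathscr L}\Big)\frac{dy}y+O^*(\mathscr L^{\kappa-1}).$$
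This also holds when $a^2>2N_1$, since then the sum is empty and $\log y=O^*(1)$. Multiply by $a^{-2}$, sum over $q\nmid a$, and use (3.2). ∎

### 4.5 Proof of the Proposition

For $N\le q^3$, part (a) follows from Lemma 6 and the first assertions of Lemmas 7 and 8. For $N>q^3$, the trivial bound $N^{1/2+\epsilon}$ suffices.

For part (b), take $W_N(y)=W(y)\omega(y/N)$ and $D'=\sum_{N\le q^2\mathscr L^{-6}}D_N^\flat$. By part (a) and Lemma 6,
$$\|D(W)-D'\|\ll\mathscr L^{\kappa/2}\log\mathscr L.$$
Summing Lemmas 8 and 9 over dyadic $N_1,N_2$ shows that $\|D'\|^2$ equals the stated main term plus $O(\mathscr L^{\kappa+1/2})$. In particular $\|D'\|\ll\mathscr L^{(\kappa+1)/2}$. The triangle inequality completes the proof. ∎

## 5. Proofs of Theorems 1 and 2

Let $|t|\le T+1$. The approximate functional equation [IK, Theorem 5.3] gives
$$L(\tfrac12+it,f)^\ell=A_f(t)+\varepsilon_f(t)^\ell\overline{A_f(t)},\qquad\varepsilon_f(t)=\varepsilon_f\Big(\frac q{4\pi^2}\Big)^{-it}\frac{\Gamma(k/2-it)}{\Gamma(k/2+it)}.$$
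Here $A_f(t)=D_f(W)$ with $W(y)=y^{-it}\Upsilon_t(y/q^{\ell/2})$, where
$$\Upsilon_t(y)=\frac1{2\pi i}\int_{(1)}\Big(\frac{\Gamma(k/2+it+s)}{(2\pi)^s\Gamma(k/2+it)}\Big)^\ell e^{s^2}y^{-s}\frac{ds}s.$$
Shifting contours shows that $\Upsilon_t(y)=1+O(T^Cy)$, and that $\partial_t^i(y\partial_y)^j\Upsilon_t(y)\ll T^C(1+y)^{-20}$ for fixed $i,j$.

By the Proposition,
$$\|A(t)\|^2=\mathcal A_\ell\mathscr L^{\ell^2}\int_0^{\ell/2}\gamma_\ell+O(T^C\mathscr L^{\ell^2-1/2}\log\mathscr L).\tag{5.1}$$
Moreover,
$$\mathcal M_{2\ell}(t)=2\|A(t)\|^2+2\Re\,\mathcal R_\ell(t),\qquad\mathcal R_\ell(t)=\mathbb E\,\overline{\varepsilon_f(t)}^{\,\ell}A_f(t)^2.\tag{5.2}$$
Since $|\mathcal R_4(t)|\le\|A(t)\|^2$, **Theorem 2** follows from (3.7).

For Theorem 1 we may assume $1/\mathscr L\le\eta\le1$. Shorter intervals are covered by Theorem 2, and longer ones can be subdivided. Put $Y=\sqrt{\mathscr L/\eta}$, so that $1/Y\le\eta$. By (5.1), (5.2) and (3.7), it suffices to prove
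$$\int_I\mathcal R_4(t)\,dt\ll\eta E,\qquad E:=T^C\mathscr L^{15}(Y+\mathscr L^{1/2}\log\mathscr L).\tag{5.3}$$

Replace $1_I$ by a smooth function $\varphi$ that equals $1$ on $I$, is supported within $1/Y$ of $I$, and satisfies $\varphi^{(n)}\ll Y^n$. By (5.1) this costs $O(T^C\mathscr L^{16}/Y)=O(\eta E)$.

Choose a smooth partition of unity $1=\sum_{j\ge0}\psi_j$ on $\mathbb R$ with uniformly bounded derivatives. Take $\psi_0$ supported in $(-\infty,1]$, and $\psi_j$ supported in $[j-1,j+1]$ for $j\ge1$. Then
$$q^{2it}A_f(t)=\sum_{j\ge0}e^{itjY}D_f(W_{j,t}),$$
where
$$W_{j,t}(y)=e^{it(v-jY)}\Upsilon_t(e^{-v})\psi_j(v/Y),\qquad v=\log(q^2/y).$$

For $0\le n\le3$, the function $T^{-C}Y^{-n}\partial_t^nW_{j,t}$ is admissible. Its support meets $[1,q^2]$ in a set of logarithmic length $O(Y)$. So the Proposition gives
$$\|\partial_t^nD(W_{j,t})\|^2\ll Y^{2n}E.$$

The function $q^{-4it}\overline{\varepsilon_f(t)}^{\,4}$ has derivatives $O(T^C)$. The contribution of a pair $(j,j')$ to $\int\varphi\,\mathcal R_4$ carries the phase $e^{it(j+j')Y}$. If $j+j'>0$, integrate by parts three times. In all cases Cauchy's inequality then bounds the contribution by $O(\eta E(1+j+j')^{-3})$. Summing over $j$ and $j'$ proves (5.3), and hence **Theorem 1**. ∎

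## 6. Proof of Theorem 3

By (5.1), (5.2) and (3.7), we must show that
$$\mathcal R_3(0)\ll\mathscr L^{17/2}\log\mathscr L.\tag{6.1}$$

### 6.1 Bilinear forms with one root number

**Lemma 10.** *Let $1\le M\ll q^2$, $N\ge1$ and $q\nmid\theta$. Suppose that:*

- *$x_m$ is supported in $[M/2,2M]$, and $|x_m|\le\tau_4(m)/\sqrt m$;*
- *$y_n$ is supported on $n\in[N/2,2N]$ with $q\nmid n$, and $|y_n|\le\tau(n)/\sqrt n$.*

*Put $\mu=\sqrt{M/(qN)}+\sqrt{MN/q^3}$. Then*
$$\mathbb E\,\bar\varepsilon_f\chi(\theta)\sum_{m,n}x_my_n\lambda_f(m)\overline{\lambda_f(n)}\ll(\log qN)^C\Big(1+\frac N{q^2}\Big)\big(\mu^{1/4}+\mu+q^{-1/2}\big).$$

*Proof.* In this proof we suppress powers of $\log qN$.

By (2.2), $\bar\varepsilon_f\lambda_f(m)=\bar\iota_k\overline{\mathfrak g(\chi)}q^{-1/2}\lambda_f(qm)$. Apply (2.3), noting that $qm\ne n$. Then use
$$\frac2{\phi(q)}\sum_{\chi(-1)=-1}\overline{\mathfrak g(\chi)}\chi(\theta)\bar\chi(x)=\sum_\pm\pm e(\mp\theta\bar x/q).$$
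The sum over $x$ becomes the Kloosterman sum $S(qm,n\mp\theta c;qc)$. This vanishes if $q\mid c$, because $q\nmid n$. Otherwise it equals $S(m,n\bar q;c)\,c_q(n\mp\theta c)$. It therefore suffices to bound
$$\sum_{q\nmid c}\frac1{c\sqrt q}\sum^*_{b\,(c)}\sum_{m,n}x_my_n\,e\Big(\frac{mb+n\overline{qb}}c\Big)\Big(1_{n\equiv\pm\theta c\,(q)}-\frac1q\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{c\sqrt q}\Big).$$

Apply Lemma 2 with $Z=\sqrt{MN/q}/c$. Group the terms by the least $j\ge0$ with $Z\ge2^{-j}$, and put $U=2^j\sqrt{MN/q}$. In the $j$th group we have $c\le U$, $c(1+Z)\le2U$, and a factor $O(8^{-j})$.

Now apply Cauchy's inequality in $b$ and $c$. By Lemma 1(a), the mean square on the $m$-side is $\ll1+U^2/M=1+4^jN/q$.

*The term $-1/q$.* The mean square on the $n$-side is likewise $\ll q^{-2}(1+4^jM/q)$. So this term contributes
$$\ll q^{-1}(1+N/q)^{1/2}(1+M/q)^{1/2}\ll q^{-1/2}(1+N/q^2)+\mu.$$

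*The congruence term.* Fix $c$ and write $n=n_0+qn'$. The exponential sum on the $n$-side has modulus $|S(\bar b/c+q\beta)|$, where $S(\alpha)=\sum_{n'}y_{n_0+qn'}e(n'\alpha)$. The points $\bar b/c$ are $1/c$-spaced, so
$$\sum^*_{b\,(c)}\int\Big|S\Big(\frac{\bar b}c+q\beta\Big)\Big|^2\Big(1+\frac{N|\beta|}{1+Z}\Big)^{-4}d\beta\ll\Big(\frac1q+\frac UN\Big)\sum_{n\equiv\pm\theta c\,(q)}|y_n|^2.$$

Let $w(n)$ be the number of $c\le U$ with $n\equiv\pm\theta c\pmod q$. Since $U(1/N+1/q)=2^j\mu$, we have $w(n)\le1+2^j\mu$ and $\sum_{n\le2N}w(n)\ll2^j\mu N$. By Cauchy's inequality,
$$\sum_n|y_n|^2w(n)\ll2^j(\mu+\mu^2)^{1/2}.$$
The product of the two mean squares is therefore
$$\ll16^j(\mu+1/q+N/q^2)(\mu+\mu^2)^{1/2}\ll16^j(1+N/q^2)(\mu^{1/2}+\mu^2).$$
Take square roots and sum against $8^{-j}$. ∎

### 6.2 Proof of (6.1)

Let $\Theta=\mathscr L^{C_1}$, where $C_1$ is a large constant. The exponents $C$ below do not depend on $C_1$.

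Split $A_f(0)$ dyadically. By part (a) of the Proposition, the blocks with $N>q^{3/2}/\Theta$ have total norm $O(\mathscr L^4\log\mathscr L)$. Since $\|A(0)\|\ll\mathscr L^{9/2}$, we may discard them.

Each remaining block equals
$$\sum_{n_1,n_2,n_3}\frac{\lambda_f(n_1)\lambda_f(n_2)\lambda_f(n_3)}{\sqrt{n_1n_2n_3}}V_N\Big(\frac{n_1n_2n_3}N\Big).$$
Split each $n_i$ dyadically, and separate the variables by Mellin inversion of $V_N$. It is then enough to prove
$$\mathbb E\,\bar\varepsilon_f^{\,3}F_1\cdots F_6\ll\mathscr L^C\Theta^{-1/12},\qquad F_i=\sum_n\frac{\lambda_f(n)}{\sqrt n}V_i\Big(\frac n{N_i}\Big),\tag{6.2}$$
for bumps $V_i$ and $N_1\ge\dots\ge N_6\ge1$ with $\Pi:=\prod N_i\ll q^3\Theta^{-2}$.

Put $X=N_3N_4N_5N_6$ and $Y=q^2/(N_1N_2)$. Since $N_1N_2\ge\Pi^{1/3}$,
$$X\ll q^2,\qquad Y\le q^2,\qquad\frac X{qY}\ll\Theta^{-2},\qquad\frac{XY}{q^3}\ll\Theta^{-2/3}.\tag{6.3}$$

By (2.1), $\mathcal X:=F_3F_4F_5F_6=\sum x(a,m)\chi(a)\lambda_f(m)$, where the sum is over $a^2m\asymp X$ and
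$$x(a,m)\ll \frac{B_4(a,m)}{a\sqrt m}\le\frac{\tau(a)^4\tau_4(m)}{a\sqrt m}.$$
Each $F_i$ is an integral of $L(\frac12+it,f)$ against a rapidly decaying function. So Theorem 2 and Hölder's inequality give $\|\mathcal X\|\ll\mathscr L^8$.

By (2.4) with $h=1$, and by (2.1), we have $F_1F_2=\varepsilon_f^2\overline{\mathcal Y}$, where
$$\mathcal Y=\sum_{b,n}y(b,n)\chi(b)\lambda_f(n),\qquad y(b,n)\ll\frac{\tau(n)}{b\sqrt n}\min(z,z^{-10}),\qquad z=\frac{b^2n}Y\ge\frac{b^2n}{q^2}.$$
The coefficients $x$ and $y$ are independent of $f$. The left side of (6.2) is $\mathbb E\,\bar\varepsilon_f\mathcal X\overline{\mathcal Y}$. We split $\mathcal Y$ into three parts.

*Terms with $q\mid n$.* Remove the factor $\lambda_f(q)$, which has modulus one. By Lemma 1(b), these terms have norm $O(\mathscr L^2q^{-1/2})$.

*Terms with $n<q$ and $b>\Theta^{1/2}$.* By Lemma 1(b), these have norm $O(\mathscr L^2\Theta^{-1/4})$.

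Both parts are acceptable in (6.2), by Cauchy's inequality and $\|\mathcal X\|\ll\mathscr L^8$.

*The remaining terms.* Here $q\nmid n$, and either $n>q$ or $b\le\Theta^{1/2}$. Fix $a$ and $b$ prime to $q$, and dyadic ranges $m\asymp M\ll X$ and $n\asymp N$. Now write $z=b^2N/Y$.

By (6.3), $MN/q^3\ll z\Theta^{-2/3}$ and $N/q^2\le z$. If $N\gg q$, then $M/(qN)\ll MN/q^3$. If $b\le\Theta^{1/2}$, then $M/(qN)\ll z^{-1}\Theta^{-1}$. In both cases Lemma 10 applies, with $\theta=a\bar b$ and
$$\mu\ll(z^{1/2}+z^{-1/2})\Theta^{-1/3}.$$
The factor $\min(z,z^{-10})$ makes the sum over dyadic $N$ converge. It also controls the range $b>q$, since $z\ge b^2/q^2$. The sums over $a$ and $b$, with weights $\tau(a)^4/(ab)$, cost $\mathscr L^C$.

This proves (6.2). Taking $C_1$ large gives (6.1), and hence **Theorem 3**. ∎
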